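# Infinitely Many Metrics with Killing Spinors on the Six-Sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many nearly Kähler structures on $S^6$, or equivalently infinitely many metrics on $S^6$ carrying a real Killing spinor. With the normalization $\mathrm{Ric}=5g$, their volumes tend to zero. They are obtained from the homogeneous structure on $S^3\times S^3$ by shrinking a circle, dividing by an involution, and inserting Taub–NUT spaces along a sphere and Atiyah–Hitchin spaces along a torus. This completes the list of spheres with infinitely many such metrics.

**Contents.** 1. Introduction. 2. Preliminaries. 3. A Collapsed Model of the Six-Sphere. 4. Approximate Solutions. 5. Uniform Linear Estimates. 6. The Nearly Kähler Structures.

## 1. Introduction

A real Killing spinor, that is, a non-zero solution of $\nabla_X\Psi=\pm\frac12X\cdot\Psi$, makes the metric Einstein and realizes equality in Friedrich's estimate for the Dirac operator [Fri80]. By Bär's theorem [Bär93], a closed simply-connected manifold with such a spinor is a round sphere, an Einstein-Sasakian or 3-Sasakian manifold, a nearly parallel $\mathrm G_2$-manifold, or a nearly Kähler 6-manifold. Hofmann [Hof22] made this correspondence explicit in the two Sasakian cases and determined the invariant Killing spinors of the homogeneous 3-Sasakian spaces. Behind such descriptions lies the existence problem: how many metrics with Killing spinors does a given manifold carry?

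The basic test case is the sphere. Starting with [BGK05], algebraic methods have produced infinitely many Einstein-Sasakian metrics on every odd-dimensional sphere of dimension at least five [CS19, LST22]. In even dimensions other than six, only the round metric occurs [Bär93]. In dimension six Killing spinors correspond to nearly Kähler structures [Gru90], for which no algebraic method is available. To our knowledge only two such structures were known on $S^6$: the round one, and the cohomogeneity one structure of Foscolo and Haskins [FH17]. We prove:

**Theorem.** *There is a sequence of nearly Kähler structures on $S^6$, with $\mathrm{Ric}=5g$, whose volumes tend to zero. In particular, $S^6$ carries infinitely many pairwise non-homothetic metrics with a real Killing spinor.*

Together with the results just quoted, this gives:

**Corollary.** *The sphere $S^n$, $n\ge2$, carries infinitely many non-homothetic metrics with a real Killing spinor if $n=6$ or if $n\geq5$ is odd. In all other dimensions it carries only the round one. Moreover, $\mathbb R^7\setminus\{0\}$ carries infinitely many non-isometric cone metrics with holonomy $\mathrm G_2$.*

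The closest earlier work is the recent preprint [Glu26]. By a gluing construction starting from the homogeneous $S^3\times S^3$, it produces infinitely many nearly Kähler structures on $S^2\times S^4$, and further families with infinitely many diffeomorphism types. It suggested that the third homology of $S^3\times S^3$ can be removed by gluing, but we use none of its results. Infinitely many Einstein metrics on $S^6$ were found by Böhm [Böh98]; his sequences do not collapse.

We also begin with $S^3\times S^3$, viewed as a circle bundle over $S^2\times S^3$. We shorten the circle and let it degenerate, as in Taub–NUT space, over two spheres. We then divide by an involution which exchanges the spheres, reverses the circle and fixes a torus. Along the torus we insert the double cover of the Atiyah–Hitchin manifold. A parity constraint forces this family to be twisted by the deck transformation, and the twist is what makes the result a sphere.

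The use of these two gravitational instantons comes from Sen [Sen97] and from Foscolo's collapsing K3 metrics [Fos19]. Gluing a family of instantons along an associative submanifold follows Joyce and Karigiannis [JK21], and collapsed circle bundles were used in $\mathrm G_2$-geometry in [FHN21]. Our perturbation scheme is a version for cones of Joyce's [Joy00, Chapters 10–11], including his device of first solving the equation up to forms of types $1$ and $7$.

Section 2 collects background. Section 3 constructs the manifold and identifies it with $S^6$. Section 4 gives approximate solutions, Section 5 proves the linear estimates, and Section 6 proves the theorem.

## 2. Preliminaries

Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, Laplacians are non-negative, and $\|\cdot\|$ is the $L^2$ norm. We put $\|\alpha\|_d=\|\alpha\|+\|d\alpha\|$. Constants $C$ are independent of the parameter $\varepsilon$.

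### 2.1. Killing Spinors and $\mathrm G_2$-Cones

Write $\Theta(\varphi)=*_\varphi\varphi$ for a positive 3-form $\varphi$ in dimension seven. An oriented orthonormal coframe $e^1,e^2,e^3$ of an associative plane and a unit normal covector $\theta$ extend uniquely to an orthonormal coframe $e^i,\theta,dx_i$ in which
$$\varphi=e^{123}-\sum e^i\wedge\omega_i,\qquad \Theta(\varphi)=\tfrac16\sum\omega_i^2-\sum e^{jk}\wedge\omega_i, \tag{1}$$
where $\omega_i=\theta\wedge dx_i+dx_j\wedge dx_k$. We use the following standard facts [Joy00, Bry06].

- **(G1)** $D\Theta_\varphi(\gamma)+*\gamma\in\mathbb R\,\Theta(\varphi)\oplus\Lambda^1\wedge\varphi$.
- **(G2)** $\iota_Y\varphi\wedge\Theta(\varphi)=3{*Y^\flat}$ and $\iota_Y\varphi\wedge\varphi=2Y^\flat\wedge\Theta(\varphi)$.
- **(G3)** A 2-form $\beta$ lies in $\mathfrak g_2$ if and only if $\beta\wedge\Theta(\varphi)=0$. In general $|{*\beta}+\beta\wedge\varphi|\le C|\beta\wedge\Theta(\varphi)|$.
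- **(G4)** If $d\varphi=0$, then $\iota_Y\varphi\wedge d\Theta(\varphi)=0$ for all $Y$.

Let $(M,g)$ be a closed oriented 6-manifold. On the cone $(\mathbb R_+\times M,\,dr^2+r^2g)$ put $t=\log r$ and $E=r\partial_r$. An $\mathrm{SU}(3)$-structure $(\omega,\Omega^\pm)$ is *nearly Kähler* if
$$\varphi=r^3(dt\wedge\omega+\Omega^+),\qquad\Theta(\varphi)=r^4(\tfrac12\omega^2-dt\wedge\Omega^-)$$
are closed. Then $\math{}$$\mathrm{Ric}=5g$, and $M$ carries a real Killing spinor [Gru90, Bär93].

A form $\gamma$ on the cone has *weight* $w$ if $\mathcal L_E\gamma=w\gamma$. Norms of such forms are taken along $r=1$. A closed $(p+1)$-form of weight $w\neq0$ is
$$\gamma=\tfrac1w d(r^w\alpha)=r^w(dt\wedge\alpha+\tfrac1wd\alpha)$$
for a unique $p$-form $\alpha$ on $M$, its *potential*. With $w'=w+5-2p$, we have
$$*\gamma=r^{w'}\big({*\alpha}+\tfrac{(-1)^{p+1}}w\,dt\wedge{*d\alpha}\big).$$
Let $e=r^{w'}(dt\wedge e'+e'')$. Integration by parts shows that $e-*\gamma$ is closed if and only if
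$$ww'\langle\alpha,\beta\rangle-\langle d\alpha,d\beta\rangle=w\int_M\beta\wedge(w'e''-de')\quad\text{for all $p$-forms }\beta. \tag{2}$$
The right side is bounded by $C\|e\|\|\beta\|_d$. We need the cases $(p,w)=(2,3),(1,1),(1,2)$, where $ww'=12,4,10$.

### 2.2. The Homogeneous Nearly Kähler Manifold $S^3\times S^3$

Let $H=\mathrm{Sp}(1)^3/\Delta\mathrm{Sp}(1)$, with the normal metric $g_0$ given by $-\frac1{12}$ times the Killing form. Thus a unit imaginary quaternion in one factor has squared length $\frac23$. The almost complex structure on $(\mathrm{Im}\,\mathbb H)^3/\Delta$ is $J=(2c+1)/\sqrt3$, where $c$ is the cyclic permutation. Denote the fundamental form by $\omega_0$, and the two closed forms on the cone by $\varphi_0$ and $\psi_0$.

**Theorem 2.1.** (Based on [MS10].) *The Killing fields of $H$ form the Lie algebra $\mathfrak{sp}(1)^3$. There is no non-zero coclosed primitive $(1,1)$-form $\alpha$ on $H$ with $\Delta\alpha=12\alpha$.*

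Let $\mathcal G$ be the group of automorphisms of $H$ generated by
$$S^1=\{(e^{s\mathbf i},1,1)\},\qquad\sigma=(\mathbf j,\mathbf j,\mathbf j),\qquad d_q=(1,q,q),\quad q\in Q_8=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}.$$
The involution $\sigma$ reverses the circle, and $Q_8$ fixes no non-zero imaginary quaternion. So there are no non-zero $\mathcal G$-invariant Killing fields.

**Lemma 2.2.** *(i) A $\mathcal G$-invariant 1-form with $d^*d\alpha=4\alpha$ or $d^*d\alpha=10\alpha$ vanishes. (ii) The $\mathcal G$-invariant 2-forms with $d^*d\alpha=12\alpha$ are the multiples of $\omega_0$.*

*Proof.* (i) By Bochner's formula, $\Delta\ge10$ on coclosed 1-forms, with equality only for Killing fields.

(ii) The form $\omega_0$ is a solution by (2). For any solution, $r^3\alpha$ is coclosed on the cone, and hence harmonic by (2). So $Y=*(r^3\alpha\wedge\psi_0)$ is a harmonic 1-form of weight $2$. Its divergence is harmonic of weight $0$, hence constant. For $\alpha=\omega_0$ we get $Y=3r\,dr$, so after subtracting a multiple of $\omega_0$ we may assume $d^*Y=0$.

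Now $dY$ is closed and coclosed, and vanishes by (2) and (i). Therefore $Y=d(r^2v)$ with $\Delta v=14v$. The eigenvalues on functions are Casimir values $\frac32\sum_{l=1}^3a_l(a_l+2)$ with integers $a_l$, so $v=0$. The equation $Y=0$ says that $\alpha$ is primitive of type $(1,1)$, and Theorem 2.1 applies. ∎

### 2.3. Two Gravitational Instantons

Let $m\in\{1,-2\}$ and $\varepsilon>0$, and put $\rho=|x|$ on $\mathbb R^3$. Let $P_m\to\mathbb R^3\setminus\{0\}$ be the circle bundle with a connection form $\theta$ of period $2\pi\varepsilon$ and curvature $\frac{m\varepsilon}2\mathrm{vol}_{S^2}$. Its Euler number is $m$. The Gibbons–Hawking metric $V^{-1}\theta^2+V|dx|^2$, with $V=1+\frac{m\varepsilon}{2\rho}$, has Kähler forms
$$\omega_i=\theta\wedge dx_i+V\,dx_j\wedge dx_k=d\lambda_i,\qquad\lambda_i=-x_i\theta+\tfrac12\Big(1+\frac{m\varepsilon}\rho\Big)(x_jdx_k-x_kdx_j). \tag{3}$$
We use two complete hyperkähler 4-manifolds $A$. Changing $\varepsilon$ merely rescales them.

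- For $m=1$, $A\cong\mathbb R^4$ is *Taub–NUT space*, the completion of (3). The group $K=\mathrm U(2)$ of lifts of rotations acts on it.
- For $m=-2$, $A$ is the *double cover of the Atiyah–Hitchin manifold* [AH88]. Its end is that of $P_{-2}$, divided by an involution which covers $x\mapsto-x$ and reverses $\theta$. There the Kähler forms agree with (3) up to errors that decay exponentially with all derivatives [GM86, SS21]. The deck transformation $\tau$ preserves the Kähler forms and rotates the circles of the end by half a turn. The space $A$ retracts onto a 2-sphere on which $\tau$ is antipodal. We put $K=\mathrm{SO}(3)\times\langle\tau\rangle$.

In both cases $K$ acts isometrically and rotates the $\omega_i$ as it rotates the $x_i$. In particular the $\omega_i$ are exact, since $\mathrm{SO}(3)$ acts trivially on cohomology. The end has $b_1=b_2=0$, so we can choose primitives $\lambda_i$ on $A$ that agree with (3) up to exponentially decaying terms. After averaging they are $K$-equivariant. We modify $\rho$ on the core of $A$ so that it is a smooth invariant function, comparable to $\varepsilon$ there.

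On Taub–NUT space the $L^2$ harmonic forms are the multiples of the anti-self-dual form
$$\varpi_A=\varepsilon^{-1}d(\theta/V)=O(\rho^{-2}),$$
whose $L^2$ norm is independent of $\varepsilon$ [HHM04]. For $m=-2$ they form a line on which $\tau$ acts by $-1$ [Hit00]. In that case we consider only $\tau$-invariant forms, and put $\varpi_A=0$.

**Lemma 2.3.** *There is a linear functional $h$ on $L^2$ forms, bounded uniformly in $\varepsilon$ and vanishing in degrees other than two, such that $\alpha^\perp=\alpha-h(\alpha)\varpi_A$ satisfies*
$$\|\rho^{-1}\alpha^\perp\|+\|\nabla\alpha^\perp\|\le C\|(d+d^*)\alpha\|.$$

*Proof.* By scaling, take $\varepsilon=1$. Let $\mathcal H$ be the completion of the compactly supported forms in the norm on the left. The curvature is $O(\rho^{-3})$, so the Bochner formula and Hardy's inequality on $\mathbb R^3$ give
$$\|\alpha\|_{\mathcal H}\le C\big(\|(d+d^*)\alpha\|+\|\rho^{-3/2}\alpha\|\big).$$
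The last term is compact, so $d+d^*\colon\mathcal H\to L^2$ has closed range.

Let $\alpha$ be in the kernel. It is an anti-self-dual 2-form, because the Bochner curvature term vanishes on all other types. Interior estimates show that it tends to zero at infinity. The refined Kato inequality $|\nabla\alpha|^2\ge\frac32\big|d|\alpha|\big|^2$ [Sea91] gives $\Delta|\alpha|^{1/2}\le C\rho^{-3}|\alpha|^{1/2}$ weakly. Comparison on the end with the supersolutions $\rho^{-1}-\rho^{-3/2}$ and $1+\rho^{-1/2}$ yields $\alpha=O(\rho^{-2})$. Hence $\alpha\in L^2$, and the kernel is $\mathbb R\varpi_A$.

For $m=-2$ take $h=0$. For $m=1$ take the pairing with a compactly supported 2-form, normalized by $h(\varpi_A)=1$. ∎

## 3. A Collapsed Model of the Six-Sphere

The circle acts freely on $H$, with orbits of constant length. Let $\xi$ be its unit generator, $\theta_0=\xi^\flat$ and $F_0=d\theta_0$. The quotient is $B=S^2\times S^3$, through
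$$[g_1,g_2,1]\longmapsto(u,b)=(g_1^{-1}\mathbf ig_1,\;g_2),$$
and $[F_0]\ne0$ in $H^2(B;\mathbb R)$. On $B$ we have commuting maps
$$\sigma(u,b)=(-\mathbf ju\mathbf j^{-1},\mathbf jb\mathbf j^{-1}),\qquad d_q(u,b)=(quq^{-1},qbq^{-1}).$$
Consider the three disjoint surfaces
$$\Sigma_\pm=\{b=e^{\pm\pi u/6}\},\qquad\Sigma_0=\{u\perp\mathbf j,\ b\in e^{\mathbb R\mathbf j}\}.$$
Each is preserved by the $d_q$. The involution $\sigma$ exchanges the spheres $\Sigma_\pm$, and its fixed set is the torus $\Sigma_0$. Write $\Sigma$ for the union, $\widetilde\Sigma$ for its preimage in $H$, and $B^\circ=B\setminus\Sigma$.

**Lemma 3.1.** *The horizontal lifts of the tangent planes of $\Sigma$ are $J$-invariant. The operator $\Delta-12$ is invertible on $Q_8$-invariant functions on $\Sigma_+$.*

*Proof.* Each circle over $\Sigma_0$ contains a fixed point of $\sigma$. There the horizontal lift is the $+1$ eigenspace of $d\sigma$, which commutes with $J$.

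The spheres are orbits of $\{(1,q,q):q\in\mathrm{Sp}(1)\}$. At $[1,e^{\pm\pi\mathbf i/6},1]$ the horizontal lift is
$$\{(0,zv,v):v\in\mathrm{span}(\mathbf j,\mathbf k)\}\bmod\Delta,\qquad z=e^{\mp\pi\mathbf i/3}.$$
It is preserved by $c$, because $0,z,1$ form an equilateral triangle. The vector with $v=\mathbf j$ has squared length $\frac23\cdot\frac13(|z|^2+|z-1|^2+1)=\frac23$, and it moves $u$ at speed $2$. So $\Sigma_\pm$ is round of curvature $6$, with eigenvalues $6l(l+1)$. The eigenspace for $12$ consists of the linear functions of $u$, and has no $Q_8$-invariants. ∎

Orient $\Sigma$ by $J$. Then $[\Sigma_-]=\sigma_*[\Sigma_+]=-[\Sigma_+]$ and $[\Sigma_0]=0$ in $H_2(B)$. We assign $m=1$ to $\Sigma_\pm$ and $m=-2$ to $\Sigma_0$, so the weighted sum of the three classes is zero.

Let $L=\mathbb R_+\times\Sigma$. By Lemma 3.1, the horizontal lifts of its tangent spaces are associative. Formula (1), with $\theta=\theta_0$, identifies $TL|_{r=1}$ with the normal bundle $\pi\colon N\to\Sigma$ of $\Sigma$ in $B$. It also provides fibre coordinates $x_i$, with respect to which $\sigma$ reverses both $x$ and $\theta_0$.

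Identify a small disc bundle in $N$ with a neighbourhood of $\Sigma$ by the exponential map, and call its components the *tubes*. The normal connection $D$ defines the global angular form $\mathsf a$ on $N\setminus\Sigma$. This closed 2-form is the horizontal extension of $\mathrm{vol}_{S^2}$ plus a horizontal curvature term linear in $x/\rho$.

**Lemma 3.2.** *There is a closed 2-form $F_1$ on $B^\circ$, invariant under the $d_q$ and anti-invariant under $\sigma$, which equals $\frac m2\mathsf a$ near $\Sigma$. For a sequence of values $\varepsilon\to0$, the form $(F_0+\varepsilon F_1)/2\pi\varepsilon$ has integral periods.*

*Proof.* Cut off the forms $\frac m2\mathsf a$ inside the tubes. The differential of their sum is a smooth form on $B$, dual to a multiple of $[\Sigma_+]+[\Sigma_-]-2[\Sigma_0]=0$. Subtract a primitive and average over the symmetries.

Near $\Sigma$, the result differs from $\frac m2\mathsf a$ by a smooth closed anti-invariant form. Its class on $\Sigma_0$ vanishes, and adding a multiple of $F_0$ makes its classes on $\Sigma_\pm$ vanish. It can then be removed by an exact form.

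Finally, $H_2(B^\circ)$ is generated by the meridian spheres and a push-off of $\Sigma_+$. The periods on the meridians are $m$. The last period is $a_0/\varepsilon+a_1$, for constants $a_0\neq0$ and $a_1$. ∎

From now on $\varepsilon$ belongs to this sequence. Let $P\to B^\circ$ be the circle bundle with connection $\theta$ of period $2\pi\varepsilon$ and curvature $F_0+\varepsilon F_1$. Since $B^\circ$ is simply-connected, $\sigma$ lifts to a map $\tilde\sigma$ reversing $\theta$. Its square is a constant rotation. This is the identity, as one sees on a normal fibre of $\Sigma_0$, where $P$ is $P_{-2}$. So $P/\tilde\sigma$ is a manifold.

Each $d_q$ has two lifts which preserve $\theta$ and commute with $\tilde\sigma$, and they differ by the half-turn $\tau$. These lifts form a finite group $\Gamma$.

On the tubes write $\theta_0=\theta_0'+\vartheta$, where $\theta_0'$ is the pullback of $\theta_0|_{\widetilde\Sigma}$ by radial parallel transport. The 1-form $\vartheta$ is basic and vanishes along $\Sigma$. The connection $\theta'=\theta-\vartheta$ on $P$ has curvature $\pi^*F_0+\frac{m\varepsilon}2\mathsf a$.

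Consider the connection-preserving identifications of $P_m$ with $P$ along normal fibres which cover oriented frames of $N$. Over $\Sigma_0$, require them also to intertwine the involutions. They form a principal $K$-bundle $Q$, on which $D$ and $\theta'$ induce a connection. Fill the two ends of $P/\tilde\sigma$ with the bundles $Q\times_KA$ over $\Sigma_+$ and $\Sigma_0$. This gives a closed 6-manifold $M_\varepsilon$ with an action of $\Gamma$.

**Proposition 3.3.** *The manifold $M_\varepsilon$ is diffeomorphic to $S^6$.*

*Proof.* The sequence $H_3(B)\to\mathbb Z^3\to H_2(B^\circ)\to H_2(B)\to0$ is exact, where $\mathbb Z^3$ is generated by the meridians. The sphere $\{\mathbf j\}\times S^3$ misses $\Sigma_0$ and meets each of $\Sigma_\pm$ once. Hence $H_2(B^\circ)$ is free on the common meridian $\mathsf m$ of $\Sigma_\pm$, the meridian $\mathsf m_0$ of $\Sigma_0$, and a class of degree one over $S^2$.

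The involution $\sigma$ acts by $-1$ on the meridians and on $H_2(B)$, hence on $H_2(B^\circ)$. The Euler class of $P$ takes the values $1$ and $-2$ on $\mathsf m$ and $\mathsf m_0$. So $P$ is simply-connected, and $\pi_2(P)$ is the kernel $\Lambda\cong\mathbb Z^2$ of the Euler class.

Let $W$ be the compact piece inserted along $\Sigma_0$, and $M'=M_\varepsilon\setminus W$. Up to homotopy, $M'$ is obtained from $P/\tilde\sigma$ by adding a submanifold of codimension four. So $\pi_1(M')=\mathbb Z_2$ and $\pi_2(M')=\Lambda$. Since $H_2(\mathbb Z_2)=0$, Hopf's theorem shows that $H_2(M')$ is a quotient of the coinvariants $\Lambda/2\Lambda$.

Fix a path $\ell$ in $P_{-2}$, over half a great circle, from a point $y$ to its image under the involution. It gives a loop which generates $\pi_1(M')$ and is contractible in $A$. As $\pi_1(\partial W)\to\pi_1(W)$ is onto, $M_\varepsilon$ is simply-connected.

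Let $\gamma$ be a loop in $\Sigma_0$, with a trivialization of $Q$ along it. The loop $\gamma\times\{y\}$ bounds a disc $\mathsf D$ in $P$. Then
$$S_\gamma=\mathsf D\cup(\gamma\times\ell)\cup\tilde\sigma\mathsf D$$
is a sphere in $P$. It is null-homologous in $M_\varepsilon$, because the two discs cancel and $\ell$ bounds in $A$. Changing the projected disc by a class $a$ changes $[S_\gamma]\in H_2(B^\circ)$ by $a-\sigma_*a=2a$. So this class can be computed modulo $2$ from any disc in $B^\circ$. We apply this three times.

1. Take a constant loop, with a trivialization which rotates once about the axis through $y$. Then $[S_\gamma]\equiv\mathsf m_0$.
2. Suppose $Q$ were trivial along $\gamma=\{\mathbf i\}\times e^{\mathbb R\mathbf j}$. This loop divides the sphere $\{\mathbf i\}\times\{b\perp\mathbf i\}$ into two discs exchanged by $\sigma$. That sphere separates the two points of $\Sigma_\pm$ in $\{\mathbf i\}\times S^3$. So $[S_\gamma]\equiv\mathsf m$ or $\mathsf m+\mathsf m_0$. Both have odd Euler number, a contradiction. Thus the monodromy along $\gamma$ lies in the component of $\tau$.
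3. It follows that $Q$ is trivial along some loop on which $u$ runs once around its circle. For this loop, $S_\gamma$ has odd degree over $S^2$.

The spheres in 1 and 3 generate $\Lambda/2\Lambda$, so $H_2(M')\to H_2(M_\varepsilon)$ is zero. We obtain an exact sequence
$$0\to H_2(M_\varepsilon)\to H_2(W,\partial W)\to H_1(M')=\mathbb Z_2\to0.$$
By 2, the local system $H^2(A)\cong\mathbb Z$ on $\Sigma_0$ is non-trivial. Hence
$$H_2(W,\partial W)\cong H^4(W)\cong H^2(\Sigma_0;H^2(A))=\mathbb Z_2,$$
and $H_2(M_\varepsilon)=0$.

The circle fibration and $W$ have Euler characteristic zero, so $\chi(M_\varepsilon)=\chi(\Sigma_+)=2$. By Poincaré duality $M_\varepsilon$ is a homotopy sphere. In dimension six it is therefore diffeomorphic to $S^6$ [Sma62, KM63]. ∎

## 4. Approximate Solutions

"Invariant" will mean $\mathcal G$-invariant on $H$ and $\Gamma$-invariant on $M_\varepsilon$. The forms constructed in this section are invariant.

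We *transplant* circle-invariant tensors from $H\setminus\widetilde\Sigma$ to $P$ by replacing $\theta_0$ with $\theta$. This respects pointwise algebraic operations, and turns $d$ into
$$d+\varepsilon F_1\wedge\iota_\xi. \tag{4}$$

Let $\chi_0(\rho)$ be a fixed cutoff, supported in the tubes and equal to $1$ near $\Sigma$. Let $\chi_\varepsilon$ be a fixed function of $\rho/\varepsilon$ which vanishes for $\rho\le R\varepsilon$ and equals $1$ for $\rho\ge2R\varepsilon$, with $R$ large. Extend $\rho$ as a fixed positive function outside the tubes.

On the inserted bundles take the Riemannian submersion metric with fibre $A$. Patch it with the transplant of $g_0$ using $\chi_0$, and call the result $\bar g$. The metrics $\varepsilon^{-2}\bar g$ have uniformly bounded geometry, and
$$\mathrm{Vol}\{\rho\le s\}\le C\varepsilon s^3,\qquad\|\rho^{-a}\|\le C_a\varepsilon^{1/2}\quad(a<\tfrac32). \tag{5}$$

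Fix finitely many vector fields $Z$ on $M_\varepsilon$, of two kinds:

- horizontal lifts of cut-off coordinate fields on $\Sigma_+$ and $\Sigma_0$, multiplied by $\chi_0$;
- horizontal lifts of cut-off coordinate fields on $B^\circ/\sigma$.

We choose them so that every point has a neighbourhood of fixed size with coordinate functions $z_1,z_2$ and fields $Z_1,Z_2$ satisfying $Z_az_b=\delta_{ab}$.

The notation $T=O(f)$ will mean
$$|(\varepsilon\nabla)^b\mathcal L_Z^aT|\le C_{a,b}f\qquad\text{for all }a,b,$$
where $\mathcal L_Z^a$ is any product of $a$ Lie derivatives along these fields. The curvature of $Q$ acts on $A$ by Killing fields of bounded length: a bounded multiple of the circle generator $\xi$ (for $m=1$), plus a rotation of length $O(\rho)$. So horizontal extensions of equivariant tensors on $A$ keep their bounds in this sense. In particular $\bar g=O(1)$.

**Proposition 4.1.** *On $\mathbb R_+\times M_\varepsilon$ there are a closed positive 3-form $\varphi$ of weight $3$ and a closed 4-form $\psi$ of weight $4$, both $O(1)$, with the following properties.*

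1. *The metric of $\varphi$ is $dr^2+r^2g_\varepsilon+O(\varepsilon)$, where $g_\varepsilon=\bar g+O(\rho)$ on the tubes.*
2. *For $\rho\ge R\varepsilon$, we have $\varphi=\varphi_0+O(\varepsilon/\rho)$ and $\psi=\psi_0+O(\varepsilon/\rho)$.*
3. *We have $\Theta(\varphi)-\psi=\varepsilon\chi_\varepsilon e_1+O(\varepsilon^2/\rho)$. Here $e_1$ is a form on the cone over $H\setminus\widetilde\Sigma$, independent of $\varepsilon$. On the tubes its coefficients are smooth functions of $(\rho,x/\rho,z)$ up to $\rho=0$, where $z\in\Sigma$.*

*Proof.* Extend the $\lambda_i$ and $\omega_i$ horizontally to $Q\times_KA$, and let $e^i$ be an oriented orthonormal coframe of $L$ of weight one. The forms
$$\eta_A=\tfrac13\iota_Ee^{123}+r^2\sum e^i\wedge\lambda_i,\qquad\mu_A=\tfrac{r^4}6\sum\lambda_i\wedge D\lambda_i-r^2\sum e^{jk}\wedge\lambda_i$$
do not depend on the coframe. We have $\lambda_i=O(\rho)$ and $D\lambda_i=\omega_i+O(\rho)$. So along $r=1$, the pair $(d\eta_A,d\mu_A)$ differs by $O(\rho)$ from the pair (1) built from the hyperkähler triple of $A$.

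Using (3) with $\varepsilon=0$ and $\theta=\theta_0'$ instead gives smooth forms $\eta_\flat,\mu_\flat$ on the cones over the tubes in $H$. Their differentials equal $\varphi_0,\psi_0$ at points over $\Sigma$. By the radial Poincaré lemma, $\varphi_0$ and $\psi_0$ have local primitives
$$\eta_0=\eta_\flat+\eta_2,\qquad\mu_0=\mu_\flat+\mu_2,$$
where $\eta_2,\mu_2$ vanish to second order over $\Sigma$. Closed forms of non-zero weight are exact. So, after shrinking the tubes, $\eta_0$ and $\mu_0$ extend to global primitives of weights $3$ and $4$. Set
$$\eta=\begin{cases}\eta_A+\chi_\varepsilon\eta_2&\text{where }\chi_0=1,\\ \eta_0+\chi_0(\eta_A-\eta_\flat)&\text{where }\chi_\varepsilon=1.\end{cases}$$
Define $\mu$ in the same way, and put $\varphi=d\eta$ and $\psi=d\mu$. Let $g_\varepsilon$ be the metric induced by $\varphi$ on $r=1$.

On the tubes, $(\varphi,\psi)$ is within $O(\rho)$ of the hyperkähler model. This proves all the claims for $\rho\le2R\varepsilon$.

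For $\rho\ge2R\varepsilon$, first replace the data of $A$ by the exact expressions (3). In the coframe $e^i,\theta',Dx_i$, the coefficients of $\varphi$ and $\psi$ are then smooth functions of $(s,\rho,x/\rho,z)$, where $s=\varepsilon/\rho$. This holds up to $s=0$ and $\rho=0$, by (3), (4) and $\varepsilon=s\rho$. At $s=0$ the pair is $(\varphi_0,\psi_0)$, and at $\rho=0$ it is the hyperkähler model. This gives 2, and positivity for small $\varepsilon$.

The form $\Theta(\varphi)-\psi$ vanishes on both of these faces, so it is $s\rho=\varepsilon$ times a smooth function. The same is true of $E^\flat-r\,dr$, with $\flat$ taken in the metric of $\varphi$. This gives 1, and Taylor expansion in $s$ gives 3. Outside the tubes everything is smooth in $\varepsilon$.

Finally, restoring the true data of $A$ changes the model by $O(e^{-\delta\rho/\varepsilon})$ and the deviation from the model by $O(\varepsilon e^{-\delta\rho/\varepsilon})$, for some $\delta>0$. The errors above therefore change by $O(\rho e^{-\delta\rho/\varepsilon})=O(\varepsilon^2/\rho)$. ∎

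From now on, norms and Hodge stars refer to $g_\varepsilon$ and its cone metric. Fix a non-zero invariant function $\zeta\ge0$ on $H$, supported outside the tubes, and put $\Xi=r^4\zeta\omega_0^2$. This form compensates for the eigenform $\omega_0$ in Lemma 2.2.

**Proposition 4.2.** *There are closed forms $\varphi'=\varphi+O(\varepsilon^{3/4})$ and $\psi'=\psi+O(\varepsilon^{3/4})$, of weights $3$ and $4$, such that*
$$\Theta(\varphi')=e+f\psi'+X\wedge\varphi'+c\,\Xi,\qquad e=O(\varepsilon^2\rho^{-5/4}),$$
*for a function $f$ of weight $0$, a 1-form $X$ of weight $1$ and a constant $c$.*

*Proof.* *Step 1: the linear problem on $H$.* We seek closed forms $\gamma_1,\kappa_1$ of weights $3,4$ and a constant $c_1$ with
$$*\gamma_1+\kappa_1+c_1\Xi=e_1.$$
By (2), this is an equation for the potential of $\gamma_1$, with operator $12-d^*d$. By Hodge theory and Lemma 2.2, its invariant cokernel is $\mathbb R\omega_0$. Since $\int\zeta\omega_0^3\ne0$, it is solvable for a suitable $c_1$.

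The Hodge decomposition expresses $\gamma_1$ and $\kappa_1$ as pseudodifferential operators of order zero applied to $e_1$. Such operators are bounded on $L^p$ for $1<p<\infty$, and so are their iterated commutators with vector fields. Hence all iterated derivatives of $\gamma_1,\kappa_1$ along vector fields tangent to $\widetilde\Sigma$ lie in every such $L^p$. Sobolev embedding on dyadic annuli in the $x$ variables shows that they are all bounded by multiples of $\rho^{-1/4}$. By (G1),
$$e_1+D\Theta_{\varphi_0}(\gamma_1)-\kappa_1-c_1\Xi=f_1\psi_0+X_1\wedge\varphi_0, \tag{6}$$
with $f_1,X_1=O(\rho^{-1/4})$.

*Step 2: boundary values.* Let $\delta_s$ be the dilation $x\mapsto sx$, lifted to the tubes in $H$ by radial parallel transport, and let $\mathcal R$ be its generator. The integral
$$\eta_3=\int_0^1\delta_s^*(\iota_{\mathcal R}\gamma_1)\,\frac{ds}s$$
converges and is $O(\rho^{3/4})$. Moreover $\gamma_1-d\eta_3=\lim_{s\to0}\delta_s^*\gamma_1$. This limit is closed and has no $Dx_i$ components. It is therefore the pullback of a smooth closed form $\gamma_\infty$ on $\mathbb R_+\times\widetilde\Sigma$. Likewise $\kappa_1=\kappa_\infty+d\mu_3$, with $\mu_3=O(\rho^{3/4})$.

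We claim that we can arrange $\iota_\xi\gamma_\infty=0$ and $\iota_\xi\kappa_\infty=0$. These are closed forms on $L$. Over $\Sigma_0$ they vanish already, because $\sigma$ fixes $\Sigma_0$ and reverses $\xi$.

For an invariant vector field $Y$ commuting with $E$, adding $(\mathcal L_Y\varphi_0,\mathcal L_Y\psi_0)$ to $(\gamma_1,\kappa_1)$ preserves (6). Let $Y$ be normal along the cone over $\Sigma_+$, and put $y=(\iota_Y\iota_\xi\varphi_0)|_L$. By (1), $y$ can be any $Q_8$-invariant 1-form of weight $3$, and $(\iota_Y\iota_\xi\psi_0)|_L=*_Ly$. So we must solve
$$dy=-\iota_\xi\gamma_\infty,\qquad d{*_Ly}=-\iota_\xi\kappa_\infty.$$
The first equation is solvable because the weight is non-zero. Adding $d(r^3v)$ to $y$ changes $d{*_Ly}$ by $r(12v-\Delta v)\mathrm{vol}_L$. So Lemma 3.1 solves the second. The equations over $\Sigma_-$ follow by symmetry, which proves the claim.

Now $\kappa_\infty=0$, and $\gamma_\infty=d\eta_L$ for a 2-form $\eta_L$ of weight $3$ on $L$.

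*Step 3: transfer to $M_\varepsilon$.* Extend $\pi^*\eta_L+\eta_3$ and $\mu_3$ to global primitives of $\gamma_1$ and $\kappa_1$. Transplant them, replacing $\eta_3,\mu_3$ by $\chi_\varepsilon\eta_3,\chi_\varepsilon\mu_3$. This gives smooth forms on $\mathbb R_+\times M_\varepsilon$. Their differentials $\gamma_1^\varepsilon,\kappa_1^\varepsilon$ are $O(\rho^{-1/4})$. By (4), they differ from $\chi_\varepsilon\gamma_1,\chi_\varepsilon\kappa_1$ by $O(\varepsilon\rho^{-5/4})$.

Put $\varphi'=\varphi+\varepsilon\gamma_1^\varepsilon$ and $\psi'=\psi+\varepsilon\kappa_1^\varepsilon$. Taylor expansion of $\Theta$, Proposition 4.1 and (6) give
$$\Theta(\varphi')-\psi'=\varepsilon c_1\Xi+\varepsilon\chi_\varepsilon(f_1\psi'+X_1\wedge\varphi')+O(\varepsilon^2\rho^{-5/4}).\qquad∎$$

## 5. Uniform Linear Estimates

As $\varepsilon\to0$, forms of bounded energy can survive in two ways: as forms on $H$, or by concentrating along $\Sigma_+$. To describe the second, define on the Taub–NUT bundle the smooth closed form
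$$\varpi=\varepsilon^{-1}\big(d(\theta'/V)-\pi^*F_0\big).$$
It differs by $O(\rho^{-1})$ from the horizontal extension of $\varpi_A$. For a function $v$ on $\Sigma_+$, anti-self-duality gives
$$*\varpi=-\mathrm{vol}_\Sigma\wedge\varpi+O(\rho^{-1}),\qquad *(dv\wedge\varpi)=-(*_\Sigma dv)\wedge\varpi+O(\rho^{-1}). \tag{7}$$
The errors tend to zero in $L^2$, by (5).

A *test family* is a family of forms of one of two types:

- $\varepsilon^{-1/2}\beta$, where $\beta$ is the transplant of a fixed form, invariant under $S^1$ and $\sigma$ and compactly supported in $H\setminus\widetilde\Sigma$;
- $\chi_0v\varpi$, for a fixed $v\in C^\infty(\Sigma_+)$.

Test families are bounded in $\|\cdot\|_d$. The next proof adapts a standard compactness argument for Maxwell's equations (cf. [Pic84]).

**Lemma 5.1.** *Let $\alpha_\varepsilon$ be invariant $p$-forms, $p\le2$, bounded in $\|\cdot\|_d$ along a sequence $\varepsilon\to0$. Suppose that their pairings with every test family tend to zero, and that their projections to the exact forms tend to zero in $L^2$. Then $\|\alpha_\varepsilon\|\to0$.*

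*Proof.* Take a fine partition of unity on $B/\sigma$, constant along normal fibres near $\Sigma$. It suffices to show that $\langle\alpha_\varepsilon,\chi\alpha_\varepsilon\rangle\to0$ along a subsequence, for each of its functions $\chi$.

Near $\operatorname{supp}\chi$, trivialize $Q$ or $P$ by parallel transport along rays. This identifies $M_\varepsilon$ with part of $\mathbb R^2\times A$ or of $\mathbb R^5\times(\mathbb R/2\pi\varepsilon\mathbb Z)$, with uniformly equivalent metrics. On the complete product write $\chi\alpha_\varepsilon=\alpha'+d\beta'$, where
$$\alpha'=(1+\Delta)^{-1}(1+d^*d)(\chi\alpha_\varepsilon),\qquad\beta'=d^*(1+\Delta)^{-1}(\chi\alpha_\varepsilon).$$
These forms and their images under $d+d^*$ are bounded in $L^2$, and they are $\tau$-invariant. If $\chi'$ is a cutoff equal to $1$ on $\operatorname{supp}\chi$, then
$$\chi\alpha_\varepsilon=\chi'\alpha'-d\chi'\wedge\beta'+d(\chi'\beta').$$
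The last term is bounded and exact, so its pairing with $\alpha_\varepsilon$ tends to zero.

On $\mathbb R^2\times A$ we have $\Delta=\Delta_{\mathbb R^2}+\Delta_A$. Applying Lemma 2.3 on each fibre gives $\alpha'=h\varpi_A+\alpha^\perp$, with $h$ bounded in $H^1(\mathbb R^2)$. It also bounds $\rho^{-1}\alpha^\perp$, $\nabla\alpha^\perp$, $\rho^{-1}\beta'$ and $\nabla\beta'$ in $L^2$.

Thus $\alpha^\perp$ and $\beta'$ have norm at most $Cs$ on $\{\rho\le s\}$. On bounded parts of $\{\rho\ge s\}$, they differ from their circle averages by at most $C_s\varepsilon$ in $L^2$. After multiplication by $\varepsilon^{1/2}$, these averages subconverge by Rellich's theorem. So $\chi'\alpha^\perp-d\chi'\wedge\beta'$ is a test family of the first type, up to an arbitrarily small error in $L^2$. The same argument treats the flat products.

It remains to consider $\chi'h\varpi_A$. By Rellich's theorem, it is $\chi_0v\varpi_A$ up to an arbitrarily small error, with $v$ smooth and fixed. In the trivialization, $\theta'/V$ differs from the form $\theta/V$ of $A$ by $\mathsf b/V$ plus a smooth form of norm at most $C\varepsilon$. Here $\mathsf b$ is a fixed primitive of $F_0|_\Sigma$. Since $|V^{-1}-1|\le C\varepsilon/\rho$, we get $\varpi-\varpi_A=d\mathsf b'$ with $|\mathsf b'|\le C/\rho$. By (5),
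$$\chi_0v\varpi_A=\chi_0v\varpi-d(\chi_0v\mathsf b')+o(1)\quad\text{in }L^2.$$
This is a test family plus a bounded exact form, so its pairing with $\alpha_\varepsilon$ tends to zero. ∎

For $p$-forms put
$$\mathcal B(\alpha,\beta)=\langle d\alpha,d\beta\rangle-\lambda\langle\alpha,\beta\rangle+l(\alpha)l(\beta),$$
in the following cases:

| $p$ | $\lambda$ | $l(\alpha)$ |
|---|---|---|
| $0$ | $0$ | $\varepsilon^{-1/2}\int\zeta\alpha\,\omega_0^3$ |
| $1$ | $4$ or $10$ | $0$ |
| $2$ | $12$ | $\varepsilon^{-1/2}\int\zeta\alpha\wedge\omega_0^2$ |

**Proposition 5.2.** *For small $\varepsilon$ and invariant $\alpha$, we have $\|\alpha\|_d\le C\sup_{\|\beta\|_d=1}|\mathcal B(\alpha,\beta)|$.*

*Proof.* Otherwise there is a sequence $\varepsilon\to0$ and forms $\alpha_\varepsilon$ with $\|\alpha_\varepsilon\|_d=1$ for which the supremum tends to zero.

The circle averages of $\varepsilon^{1/2}\alpha_\varepsilon$ subconverge weakly, on compact subsets of $H\setminus\widetilde\Sigma$, to an invariant form $\alpha$ with $\alpha,d\alpha\in L^2$. Test families of the first type show that $\alpha$ solves the corresponding homogeneous equation there. Since $\widetilde\Sigma$ has codimension three, there are cutoffs vanishing near it whose gradients tend to zero in $L^2$. So the equation holds on all of $H$.

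For $p=1$, Lemma 2.2 gives $\alpha=0$. For $p=0$ or $2$, testing with $1$ or $\omega_0$ shows that the rank-one term vanishes. Then $\alpha$ is a multiple of $1$ or $\omega_0$, by Lemma 2.2 in the second case. As the rank-one term vanishes, this multiple is zero. Thus $l(\alpha_\varepsilon)\to0$, and the pairings with test families of the first type tend to zero.

For $p=2$, (7) and Stokes' theorem give
$$\langle d\alpha_\varepsilon,d(\chi_0v\varpi)\rangle=-\int d\alpha_\varepsilon\wedge\chi_0(*_\Sigma dv)\wedge\varpi+o(1)=\langle\alpha_\varepsilon,\chi_0(\Delta v)\varpi\rangle+o(1).$$
So $\langle\alpha_\varepsilon,\chi_0(\Delta v-12v)\varpi\rangle\to0$ for every $v$. By Lemma 3.1 and averaging over $\Gamma$, the pairings with all test families of the second type tend to zero.

For $p>0$ we have $\lambda\ne0$, and testing with exact forms shows that the exact part of $\alpha_\varepsilon$ tends to zero. Lemma 5.1 gives $\|\alpha_\varepsilon\|\to0$. Taking $\beta=\alpha_\varepsilon$ then gives $\|d\alpha_\varepsilon\|\to0$, a contradiction. ∎

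For the nonlinear problem we use the norms
$$\|T\|_n=\sum_{a+b\le n}\|(\varepsilon\nabla)^b\mathcal L_Z^aT\|,$$
summed over all choices of the fields $Z$.

**Proposition 5.3.** *(i) We have $\sup|T|\le C\varepsilon^{-2}\|T\|_6$.*

*(ii) Let $\varepsilon$ be small, and let $e$ be an invariant 4-form of weight $4$. There are invariant closed forms $\gamma,\kappa$ of weights $3,4$ and a constant $c$, all linear in $e$, with*
$$*\gamma+\kappa+c\,\Xi=e,\qquad\|\gamma\|_{12}\le C\|e\|_{12}.$$

*Proof.* (i) Let $F=\sum_{b\le4}|(\varepsilon\nabla)^bT|^2$. By bounded geometry, $|T|^2$ at a point is at most $C\varepsilon^{-6}$ times the integral of $F$ over the $\varepsilon$-ball about it. With $z_1,z_2$ centred at the point, this ball lies in $\{|z_1|,|z_2|\le C\varepsilon\}$.

Apply the one-dimensional inequality $\int_{|z|\le C\varepsilon}|f|\le C'\varepsilon\int(|f|+|f'|)$ along the flow lines of $Z_1$, and then along those of $Z_2$. These fields have bounded divergence. The integral is therefore at most
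$$C\varepsilon^2\int\big(F+|Z_1F|+|Z_2F|+|Z_2Z_1F|\big)\le C\varepsilon^2\|T\|_6^2.$$

(ii) The symmetric form $\mathcal B$ is invertible on invariant 2-forms, by Proposition 5.2. So we can solve
$$\mathcal B(\alpha,\beta)=-3\int\beta\wedge(4e''-de')\quad\text{for all }\beta.$$
Let $\gamma$ have potential $\alpha$, and put $c=-l(\alpha)/(12\sqrt\varepsilon)$. By (2), $\kappa=e-c\,\Xi-*\gamma$ is closed. Moreover $\|\gamma\|+\sqrt\varepsilon|c|\le C\|e\|$.

By density we may assume that $e$ is smooth. Then $\alpha$ is smooth by Hodge theory.

For the derivatives, let $\hat\gamma,\hat\kappa$ be any closed forms of weights $3,4$, not necessarily invariant. Let $\hat\alpha$ be the potential of $\hat\gamma$, and $\hat\alpha_c$ its projection to the closed forms. Taking $\beta=\hat\alpha-2\hat\alpha_c$ in (2) gives
$$\|\hat\gamma\|\le C\big(\|{*\hat\gamma}+\hat\kappa\|+\|\hat\alpha-\hat\alpha_c\|\big).$$
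Apply this to $\hat\gamma=\mathcal L_Z^a\gamma$ and $\hat\kappa=\mathcal L_Z^a\kappa$. By Cartan's formula, $\mathcal L_Z^a\alpha$ differs from a closed form by $\iota_Zd\mathcal L_Z^{a-1}\alpha$. Also, $*\hat\gamma+\hat\kappa$ differs from $\mathcal L_Z^a(e-c\,\Xi)$ by terms with fewer Lie derivatives of $\gamma$ and with coefficients $O(1)$. Induction on $a$ bounds all $\|\mathcal L_Z^a\gamma\|$.

Finally, $d\hat\gamma=0$ and $d{*\hat\gamma}=d(*\hat\gamma+\hat\kappa)$. Interior estimates for $d+d^*$ on $\varepsilon$-balls in the cone now bound $\|(\varepsilon\nabla)^b\mathcal L_Z^a\gamma\|$, again by induction on $a$. ∎

## 6. The Nearly Kähler Structures

We first solve the equation up to the auxiliary terms, and then show that these terms are closed.

**Proposition 6.1.** *For small $\varepsilon$ there is a smooth invariant closed 3-form $\tilde\varphi$ of weight $3$, with $|\tilde\varphi-\varphi|\le C\varepsilon^{1/2}$, such that*
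$$d\Theta(\tilde\varphi)=df\wedge\psi'+dX\wedge\varphi'+c\,d\Xi. \tag{8}$$
*Here $f$ and $X$ are invariant of weights $0$ and $1$, and $c$ is a constant.*

*Proof.* By (G1) and Taylor expansion,
$$\Theta(\varphi'+\gamma)=\Theta(\varphi')-*\gamma+f_\gamma\psi'+X_\gamma\wedge\varphi'+\mathcal N(\gamma),$$
where $f_\gamma$ and $X_\gamma$ are pointwise linear in $\gamma$. The remainder $\mathcal N$ is a smooth pointwise function of $\gamma$ with $\mathcal N(0)=0$. Its linear part is $O(\varepsilon^{3/4})$, since this is the size of $\Theta(\varphi')-\psi'$ and of $*_{\varphi'}-*$.

When at most twelve derivatives are distributed over a product, all factors but one receive at most six. So Proposition 5.3(i) gives
$$\|\mathcal N(\gamma)-\mathcal N(\gamma')\|_{12}\le C\Big(\varepsilon^{3/4}+\varepsilon^{-2}\big(\|\gamma\|_{12}+\|\gamma'\|_{12}\big)\Big)\|\gamma-\gamma'\|_{12},$$
as long as $\varepsilon^{-2}\|\gamma\|_{12}$ and $\varepsilon^{-2}\|\gamma'\|_{12}$ are small.

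By (5), the error $e$ in Proposition 4.2 satisfies $\|e\|_{12}\le C\varepsilon^{5/2}$. By Proposition 5.3(ii) and the contraction principle, the equation
$$*\gamma+\kappa+c'\Xi=e+\mathcal N(\gamma)$$
has a solution with $\gamma,\kappa$ closed and $\|\gamma\|_{12}\le C\varepsilon^{5/2}$. In particular $|\gamma|\le C\varepsilon^{1/2}$.

The equations $d\gamma=0$ and $d(*\gamma-\mathcal N(\gamma))=d(e-c'\Xi)$ form a quasilinear system with injective symbol, so $\gamma$ is smooth. Put $\tilde\varphi=\varphi'+\gamma$. Then $\Theta(\tilde\varphi)=\kappa+f\psi'+X\wedge\varphi'+c\,\Xi$ for suitable $f,X,c$, and (8) follows. ∎

**Lemma 6.2.** *For small $\varepsilon$, every invariant closed 2-form $\beta$ of weight $1$ or $2$ satisfies $\|\beta\|\le C\|\beta\wedge\psi'\|$.*

*Proof.* The form $\beta\wedge\varphi'$ is closed. So (2) and Proposition 5.2 with $p=1$ give $\|\beta\|\le C\|{*\beta}+\beta\wedge\varphi'\|$. By (G3), the right side is at most $C\|\beta\wedge\psi'\|+C\varepsilon^{3/4}\|\beta\|$. ∎

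**Proposition 6.3.** *For small $\varepsilon$, we have $d\Theta(\tilde\varphi)=0$.*

*Proof.* Put $S=\|df\|+\|dX\|+\sqrt\varepsilon|c|$. Write $\approx$ for equality up to an error of $L^2$ norm at most $C\varepsilon^{1/2}S$.

Define a 6-form $\Upsilon$ by $Y^\flat\wedge\Upsilon=\iota_Y\varphi'\wedge d\Xi$ for all $Y$. It is bounded, so $\|\Upsilon\|\le C\sqrt\varepsilon$. Taking $Y=E$ shows that its restriction to $M_\varepsilon=\{r=1\}$ is $4\zeta\omega_0^3+o(1)$. Hence $\int_{M_\varepsilon}\Upsilon\ge\varepsilon/C$.

Insert (8) into (G4) for $\tilde\varphi$, and use (G2). This gives
$$3{*df}+2\,dX\wedge\psi'+c\,\Upsilon\approx0. \tag{9}$$
The form $dX\wedge\psi'$ is closed of weight $5$. Let $\nu$ be its potential. Restricting (9) to $M_\varepsilon$ gives $\frac25d\nu+c\,\Upsilon\approx0$. Integrating, and using $\mathrm{Vol}(M_\varepsilon)\le C\varepsilon$, we get
$$\sqrt\varepsilon|c|\le C\varepsilon^{1/2}S.$$
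Therefore $d\nu\approx0$, and the $dt$ component of (9) gives $3{*df}\approx2\nu$ on $M_\varepsilon$.

Subtract a constant from $f$ so that $l(f)=0$. Then $\|f\|\le C\|df\|$, by Proposition 5.2 with $p=0$. Consequently
$$3\|df\|^2\le2\Big|\int df\wedge\nu\Big|+C\varepsilon^{1/2}S\|df\|=2\Big|\int f\,d\nu\Big|+C\varepsilon^{1/2}S\|df\|\le C\varepsilon^{1/2}S\|df\|.$$
So $df\approx0$. Now (9) gives $dX\wedge\psi'\approx0$, and Lemma 6.2 gives $dX\approx0$. Altogether $S\le C\varepsilon^{1/2}S$, so $S=0$. ∎

*Proof of the Theorem.* The $\mathrm G_2$-structure $\tilde\varphi$ is torsion-free, and $\mathcal L_E\tilde\varphi=3\tilde\varphi$. It remains to show that its metric is a cone.

In this metric, $\nabla E$ is the identity plus a skew endomorphism which annihilates $\tilde\varphi$. So $dE^\flat$ is an invariant closed 2-form of weight $2$ with $dE^\flat\wedge\Theta(\tilde\varphi)=0$. Lemma 6.2 gives $\|dE^\flat\|\le C\varepsilon^{1/2}\|dE^\flat\|$, and hence $\nabla E=\mathrm{Id}$.

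The metric is therefore a cone with radial function $|E|$. This function has weight one, so the link $\{|E|=1\}$ is a graph over $M_\varepsilon$. By Proposition 3.3 the link is diffeomorphic to $S^6$. By Section 2.1 it is nearly Kähler, has $\mathrm{Ric}=5g$, and carries a real Killing spinor.

Its metric differs from $g_\varepsilon$ by at most $C\varepsilon^{1/2}$, so its volume is at most $C\varepsilon$ by (5). Let $\varepsilon\to0$ along the sequence of Lemma 3.2. The volumes tend to zero, and metrics with the same positive Einstein constant and different volumes are not homothetic. ∎

*Proof of the Corollary.* The odd dimensions $n\ge5$ are covered by [CS19, LST22], and $n=6$ by the Theorem. Even dimensions $n\ne6$ are covered by [Bär93], and Einstein 3-manifolds have constant curvature. Finally, the cone over a closed simply-connected nearly Kähler 6-manifold other than the round sphere has holonomy exactly $\mathrm G_2$ [Bär93]. ∎

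## References

[AH88] M. Atiyah and N. Hitchin. *The Geometry and Dynamics of Magnetic Monopoles*. Princeton University Press, 1988.

[Bär93] C. Bär. Real Killing spinors and holonomy. *Comm. Math. Phys.* 154, 1993.

[BGK05] C. Boyer, K. Galicki, and J. Kollár. Einstein metrics on spheres. *Ann. of Math.* 162, 2005.

[Böh98] C. Böhm. Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces. *Invent. Math.* 134, 1998.

[Bry06] R. Bryant. Some remarks on $\mathrm G_2$-structures. In *Proceedings of the Gökova Geometry-Topology Conference 2005*, 2006.

[CS19] T. Collins and G. Székelyhidi. Sasaki–Einstein metrics and K-stability. *Geom. Topol.* 23, 2019.

[FH17] L. Foscolo and M. Haskins. New $\mathrm G_2$-holonomy cones and exotic nearly Kähler structures on $S^6$ and $S^3\times S^3$. *Ann. of Math.* 185, 2017.

[FHN21] L. Foscolo, M. Haskins, and J. Nordström. Complete noncompact $\mathrm G_2$-manifolds from asymptotically conical Calabi–Yau 3-folds. *Duke Math. J.* 170, 2021.

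[Fos19] L. Foscolo. ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface. *J. Differential Geom.* 112, 2019.

[Fri80] T. Friedrich. Der erste Eigenwert des Dirac-Operators einer kompakten, Riemannschen Mannigfaltigkeit nichtnegativer Skalarkrümmung. *Math. Nachr.* 97, 1980.

[Glu26] *A gluing construction for nearly Kähler and nearly parallel $\mathrm G_2$-structures*. Preprint, arXiv:2612.29430, 2026.

[GM86] G. Gibbons and N. Manton. Classical and quantum dynamics of BPS monopoles. *Nuclear Phys. B* 274, 1986.

[Gru90] R. Grunewald. Six-dimensional Riemannian manifolds with a real Killing spinor. *Ann. Global Anal. Geom.* 8, 1990.

[HHM04] T. Hausel, E. Hunsicker, and R. Mazzeo. Hodge cohomology of gravitational instantons. *Duke Math. J.* 122, 2004.

[Hit00] N. Hitchin. $L^2$-cohomology of hyperkähler quotients. *Comm. Math. Phys.* 211, 2000.

[Hof22] J. Hofmann. Homogeneous Sasakian and 3-Sasakian structures from the spinorial viewpoint. arXiv preprint, 2022.

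[JK21] D. Joyce and S. Karigiannis. A new construction of compact torsion-free $\mathrm G_2$-manifolds by gluing families of Eguchi–Hanson spaces. *J. Differential Geom.* 117, 2021.

[Joy00] D. Joyce. *Compact Manifolds with Special Holonomy*. Oxford University Press, 2000.

[KM63] M. Kervaire and J. Milnor. Groups of homotopy spheres I. *Ann. of Math.* 77, 1963.

[LST22] Y. Liu, T. Sano, and L. Tasin. Infinitely many families of Sasaki–Einstein metrics on spheres. arXiv preprint, 2022.

[MS10] A. Moroianu and U. Semmelmann. The Hermitian Laplace operator on nearly Kähler manifolds. *Comm. Math. Phys.* 294, 2010.

[Pic84] R. Picard. An elementary proof for a compact imbedding result in generalized electromagnetic theory. *Math. Z.* 187, 1984.

[Sea91] W. Seaman. Harmonic two-forms in four dimensions. *Proc. Amer. Math. Soc.* 112, 1991.

[Sen97] A. Sen. A note on enhanced gauge symmetries in M- and string theory. *J. High Energy Phys.* 09, 1997.

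[Sma62] S. Smale. On the structure of manifolds. *Amer. J. Math.* 84, 1962.

[SS21] B. Schroers and M. Singer. $D_k$ gravitational instantons as superpositions of Atiyah–Hitchin and Taub–NUT geometries. *Q. J. Math.* 72, 2021.
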